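\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\Ter}{\mathcal{T}}
\newcommand{\Bad}{\mathcal{B}}
\newcommand{\Off}{\mathcal{U}}
\newcommand{\Good}{\mathcal{G}}
\newcommand{\Gen}{\mathcal{L}}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\ch}[1]{\mathsf{#1}}
\newcommand{\hi}{\mathfrak{h}}
\newcommand{\ci}{\mathfrak{c}}
\newcommand{\ti}{\mathfrak{t}}

\begin{document}

\title{Phase coexistence for an attractive spin system on the line:\\
the positive rates problem in continuous time}
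\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gray proved in 1982 that an attractive spin system on $\Z$ with strictly positive flip rates is ergodic when the interaction is between nearest neighbors. We show that this theorem does not extend to finite range. We construct a two-state, continuous-time spin system on $\Z$ with two invariant measures, whose rates are translation invariant, of finite range, strictly positive and attractive. The rates can be taken arbitrarily close to a constant. The two phases survive small perturbations, including stirring. In the description of attractive dynamics by monotone boolean functions and their pivotal sets, we make the pivotal set survive by letting it climb an infinite hierarchy of monotone circuits. These circuits use no clock, and they are constantly rebuilt from rare fluctuations of the noise.
\end{abstract}
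\tableofcontents

\section{Introduction}
A spin system on $\Z$ is a continuous-time Markov process in which each site flips its spin at a rate depending on the spins nearby. We ask whether such a system can remember its initial condition forever.

\paragraph{Notations.} The state space is $\{0,1\}^\Z$ with the coordinate-wise order. We write $\eta^x$ for the configuration $\eta$ flipped at $x$, and $\eta_{x+\cdot}$ for its translate. A function is \emph{local} if it depends on finitely many spins.

\paragraph{Flip-rate function.} A local function $c\geq 0$ defines a translation-invariant spin system $(X_t)$ with generator
\[
\Gen\varphi(\eta)=\sum_{x\in\Z}c(\eta_{x+\cdot})\big(\varphi(\eta^x)-\varphi(\eta)\big).
\]
The system is \emph{ergodic} if its law converges to the same measure from every initial condition.

\begin{hypothesis}[Positive rates]\label{hyp:pos}
$c(\eta)>0$ for all $\eta$.
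\end{hypothesis}
\begin{hypothesis}[Attractiveness]\label{hyp:att}
The function $c$ is increasing on $\{\eta(0)=0\}$ and decreasing on $\{\eta(0)=1\}$.
\end{hypothesis}

\paragraph{Ergodicity and the pivotal set.} Ergodicity can be phrased in terms of Tran's approach to attractive systems \cite{Tran}, which builds on information percolation \cite{LS}; see also \cite{Gray86}. Under the two hypotheses, the dynamics consists of updates by increasing boolean functions at Poisson times. Two of these functions are constant, and the corresponding updates are called \emph{oblivious}. Given the updates, $X_t(0)$ is an increasing boolean function of $X_0$. Its \emph{pivotal set} is the set of coordinates on which it really depends. By monotonicity, this set is non-empty exactly when the all-zero and all-one inputs give different values. Hence the system is ergodic if and only if the pivotal set dies out. In \cite{Tran}, this is proved for the Glauber-Exclusion process at high temperature, by comparing the history with an idealized particle system from which it differs only when particles collide.

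\paragraph{The positive rates problem.} The positive rates conjecture asserted that one-dimensional systems of finite range with positive rates are ergodic; see \cite{Liggett,Gray01}. Gray \cite{Gray82} proved it for attractive nearest-neighbor spin systems. G\'acs \cite{Gacs86,Gacs01} refuted it in general, in both discrete and continuous time, with rules that have many states and are not monotone. To our knowledge, the following case has remained open.
\begin{center}
\emph{Is every spin system on $\Z$ satisfying Hypotheses \ref{hyp:pos} and \ref{hyp:att} ergodic?}
\end{center}

\paragraph{Literature.} In two dimensions, Toom \cite{Toom} obtained non-ergodic monotone systems from rules that erode finite islands of both signs. No monotone two-state rule does this on the line; see \cite{GacsToom}, and \cite{GT} for monotone eroders with more states. On the ergodic side, recent work treats one-sided nearest-neighbor systems \cite{GM25,GM26} and systems with an invariant Bernoulli measure \cite{MT}. On the non-ergodic side, \cite{MST} obtains two phase transitions by using G\'acs's automaton as a black box.

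\paragraph{Our contribution.} We answer the question in the negative: in contrast with \cite{Tran}, the pivotal set survives. Since only the two extremal inputs matter, we need only an upper bound on the process started from zeros and a lower bound on the process started from ones. Both come from idealized systems of sparse particles, and collisions affect only the upper bound. These particle systems form a hierarchy, and the history of a spin climbs it forever without meeting a fault.

Two features of attractive dynamics in continuous time shape the construction. First, a monotone rule cannot repair a structure by deleting surplus information. We therefore give every structure a finite lifetime, and let the oblivious updates start new ones. Second, a monotone rule cannot shorten a long signal while preserving a short one, so we have no way to keep the sites synchronized. Our particles have exact positions but very uncertain times, and each transmission is triggered by a fresh rare event.

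Several ideas are borrowed. Hierarchical self-simulation with bursts of faults is due to G\'acs \cite{Gacs86,Gacs01}, after Cirel'son \cite{Cir} and Kurdyumov. Our self-reference with growing scales follows \cite{DRS}. We also use majority voting \cite{vN}, superimposed codes \cite{KS,Bloom}, and the classical dual-rail form of a circuit. No theorem of these papers is needed.

\section{Results}
For $\gamma\in(0,1/2)$ and a local increasing function $f:\{0,1\}^\Z\to\{0,1\}$, let
\begin{equation}\label{eq:rates}
c(\eta)=\begin{cases}\frac12+\gamma f(\eta)&\text{if }\eta(0)=0,\\[2pt] \frac12-\gamma f(\eta)&\text{if }\eta(0)=1.\end{cases}
\end{equation}
These rates satisfy Hypotheses \ref{hyp:pos} and \ref{hyp:att}.

\begin{theorem}[Phase coexistence]\label{thm:main}
For every sufficiently small $\gamma>0$ there is a local increasing boolean function $f$ such that the spin system with rates \eqref{eq:rates} has at least two invariant measures.
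\end{theorem}

In particular, the pivotal set survives with positive probability, although a proportion $1-\gamma$ of the updates is oblivious. Our second result shows that no fine tuning is involved.

\begin{theorem}[Stability]\label{thm:stable}
For the system of Theorem \ref{thm:main} there is $\varepsilon>0$ with the following property. Let $\Gen'$ be a translation-invariant generator of finite range whose jumps modify a pair of adjacent spins, at total rate at most $\varepsilon$ per pair. Then $\Gen+\Gen'$ has at least two invariant measures.
\end{theorem}

\begin{remark}
Taking for $\Gen'$ a slow symmetric exclusion process gives a non-ergodic attractive Glauber-Exclusion process on $\Z$. Any local rate function close to $c$ is the sum of a multiple of $c$ and a small non-negative function, so it is non-ergodic too. The range of $f$ is very large, and we prove nothing about small ranges.
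\end{remark}

\paragraph{Structure of the proof.} Section \ref{sec:models} introduces networks and circuits, and reduces both theorems to three propositions. Section \ref{sec:general} shows that circuits can simulate networks, and that networks can correct faults. Section \ref{sec:base} defines the rare events and the function $f$. Section \ref{sec:layout} shows how a network runs the circuit of the next level. These steps are deterministic. The probability estimates are in Section \ref{sec:proba}.

\section{Monotone networks and circuits}\label{sec:models}
\subsection{Graphical construction and scales}
Each site carries a Poisson clock of rate $1$ on $\R$, and each ring has an independent uniform label in $[0,1]$. At a ring at $x$, the spin becomes $1$ if the label is at most $1/2$, becomes $0$ if it exceeds $1/2+\gamma$, and becomes $f(\eta_{x+\cdot})$ otherwise. Each pair of adjacent sites also receives \emph{defects} at rate $\varepsilon$. At a defect, its two spins may change in any way. We denote by $X^0$ and $X^1$ the processes that are all-zero and all-one up to time $-T$ and then follow these marks. Paths are left-continuous.

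We choose a small $h$ with $1/h\in\Z$, then large integers $m_*$ and $r_*$, then any $\gamma\leq h/20$, then a large integer $\ell$, and finally $\varepsilon$. The parameters of level $k\geq0$ are
\begin{gather*}
n=2^{\lfloor \ell 2^{k/4}\rfloor},\qquad J=n^{100h},\qquad K=n^{0.6},\qquad Q=n^{0.3},\qquad \kappa=20^k\,10^{12}\ell^2,\\
r=r_*\lceil 2^{k/12}\rceil,\qquad M=4r+1,\qquad \tau=512K,\qquad \Lambda=512M(4\kappa^2)^{M+1},\qquad R=5\Lambda .
\end{gather*}
Fractional powers of $n$ are rounded down to powers of $2$. We write $n_k,J_k,\dots$ when the level must be shown, and a prime on a parameter refers to level $k+1$. The units of space and time are
\[
a_0=n_0^5,\qquad b_0=4,\qquad a'=Qa,\qquad b'=n\Lambda b .
\]
The notations $O(\cdot)$ and $o(\cdot)$ refer to $\ell\to\infty$ and are uniform in $k$. Since $\log\Lambda=O(2^{k/12}(k+\log\ell))$ and $1.189<2^{1/4}<1.19$, we have
\begin{equation}\label{eq:sizes}
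n'=n^{2^{1/4}+o(1)},\qquad \kappa,\ 2^M,\ \Lambda=n^{o(1)},\qquad a\geq n^{1.5},\qquad ab\leq n^{12},
\end{equation}
the last two by induction. A \emph{point} is an element $z=(x,t)$ of $\Z\times\R$. For a point or a set of points $D$, let $\Bx_k(D;u,v)$ be the set of points within $ua_k$ in space and $vb_k$ in time of some point of $D$.

\subsection{Networks}
A \emph{particle} is a pair $(x,w)$, where $x$ is a site and the \emph{word} $w$ is an integer in $[0,n^5)$. A \emph{history} assigns a set of particles to each time.

\begin{definition}[Network]
A network with time unit $b$, range $K$ and radius $R$ has finitely many \emph{channels}, some of which are \emph{inputs}, and finitely many \emph{rules}. A rule has a target channel that is not an input, and \emph{premises} $(j,d)$, where $j$ is a channel and $d\in\{0,\pm Ka\}+\{0,\pm a\}$. It acts on one set of particles for each premise, in one of two ways.
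\begin{itemize}
\item A \emph{meet} has at most $M$ premises and returns their intersection. A meet with one premise is a \emph{wire}.
\item A \emph{map} has two premises and a partial \emph{word function} $g$. From $A_1$ and $A_2$ it returns all $(x_1,g(w_1,w_2,x_2-x_1))$ with $(x_i,w_i)\in A_i$ and $|x_2-x_1|\leq a$.
\end{itemize}
\end{definition}

A map can act on a single channel by using it twice. Given a history $H_j$ for each channel, a premise $(j,d)$ has a lower and an upper value:
\[
A^-(t)=\bigcup_{s\in[b,\,2b]}H_j(t-s)+d,\qquad A^+(t)=\bigcup_{s\in[b/\kappa,\,\kappa b]}H_j(t-s)+d .
\]
The premise is \emph{crowded} at $(x,t)$ if $A^+(t)$ has more than $J$ particles within $Ra$ of $x$. The \emph{lower output} of a rule is what it returns on the lower values. The \emph{upper output} is what it returns on the upper values, with two modifications.
\begin{itemize}
\item In a meet, we first add to each premise all particles at the points where it is crowded.
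\item In a map, we add all particles at $(x,t)$ to the output if one premise is crowded there and both have a particle within $Ra$ of $x$.
\end{itemize}
Thus the upper output of a meet is contained in any premise that is not crowded. This is how crowding will be removed.

\begin{definition}[Solutions of a network]
Fix a set $F$ of points, called \emph{faults}, and an upper and a lower history for each input. A family $H$ is an \emph{upper solution after $\theta$} if, at times $t>\theta$, each channel contains all particles at the points of $F$, together with the upper outputs of its rules or its upper input history. It is a \emph{lower solution after $\theta$} if, at times $t>\theta$, each particle of a channel lies outside $F$ and belongs to a lower output of one of its rules or to its lower input history.
\end{definition}

To \emph{compute} a channel is to give it the smallest history allowed in an upper solution, or the largest allowed in a lower solution. Channels that depend on each other acyclically can be computed for all times. Since delays are bounded below, any channels can be computed forward from a given past.

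\subsection{Circuits}
\paragraph{Registers.} The \emph{code} of a particle $(y,w)$ seen from a site $x$ is $y-x+10aw$. For a set $A$ of particles, $\reg_x(A)$ is an array of bits indexed by $(p,u,\bar p,\bar u)$, where $1\leq p,\bar p\leq J^3$, $u\in\Z/p\Z$ and $\bar u\in\Z/\bar p\Z$. The bit is $1$ if some particle of $A$ has a code congruent to $u$ modulo $p$ and to $\bar u$ modulo $\bar p$. The register of a union is the bitwise OR of the registers. Moreover, $\reg_x(A+d)$ is obtained from $\reg_y(A)$ by a permutation of the bits depending only on $y+d-x$.

Let $H_i$ be a history and $z=(x,t)$. Let $\reg^+_z(H_i)$ be the register of the particles of $H_i(t)$ within $a$ of $x$ if there are at most $J$ of them, and the all-one array otherwise. Let $\reg^-_z(H_i)$ be the register of the particles within $a$ of $x$ that belong to $H_i(s)$ for some $|s-t|\leq b/4$.

\paragraph{Gates and hosts.} A \emph{circuit} for a network is a finite set of \emph{gates}, arranged in layers. A copy of it is placed at each point of a set of \emph{hosts}. A gate has two \emph{ports}, and a port is \emph{on} if one of its \emph{feeders} has value $1$. An internal feeder is a gate of an earlier layer of the same host. An external feeder is an output gate of another host, and this relation depends only on the gates, the port and the difference of the two sites.

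There is one \emph{output gate} for each bit of the register of each channel. Its second port is an \emph{alarm}, which for now counts as always on. There is also one \emph{input gate}, without feeders, for each bit of the register of each input channel.

\begin{definition}[Solutions of a circuit]
Fix sets of hosts $S^+$ and $S^-$. An \emph{upper solution after $\theta$} assigns values $v(z,\sigma)\in\{0,1\}$ to all gates $\sigma$ of all $z\in S^+$, so that for hosts later than $\theta$:
\begin{itemize}
\item all values are $1$ if $z\in F$;
\item the input gates dominate $\reg_z^+$ of the upper input histories;
\item any other gate has value $1$ if both its ports are on, external feeders being taken from hosts earlier than $z$ by a time in $[b/\kappa,\kappa b]$.
\end{itemize}
A \emph{lower solution after $\theta$} assigns values on $S^-$, so that for hosts later than $\theta$:
\begin{itemize}
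\item the input gates are dominated by $\reg_z^-$ of the lower input histories;
\item any other gate has value $1$ only if both its ports are on, external feeders being taken from hosts earlier than $z$ by a time in $[b/2,3b]$.
\end{itemize}
\end{definition}

\subsection{Proof of the theorems}
For every $k$ we will construct:
\begin{itemize}
\item a network $\Net_k$ with time unit $b$, range $K$ and radius $5$, containing a channel $\ch{Out}$;
\item a circuit $\Gamma_k$ for $\Net_k$;
\item a network $\Net_k^*$ with time unit $\Lambda b$, range $\tau$ and radius $R$, containing a channel $\ch{Pay}$.
\end{itemize}
Each object in the following chain simulates the next:
\[
\text{spin system}\to\Gamma_0\to\Net_0\to\Net_0^*\to\Gamma_1\to\Net_1\to\Net_1^*\to\cdots
\]
We will also define faults $F_k$ for $\Net_k$ and $\Gamma_k$, faults $F_k^*$ for $\Net_k^*$, hosts $S_k^\pm$, and input histories. These are functions of the Poisson marks and do not depend on $T$.

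The channels $\ch{Pay}$ and $\ch{Out}$ pass one bit down the hierarchy. The channel $\ch{Out}$ is the end of a \emph{delay line}, which is a chain of $5\kappa^2$ wires of displacement $0$. An upper solution of $\Net_k$ is \emph{quiet} if $\ch{Out}$ is empty in $\Bx_k(0;10,\kappa)$. A lower solution is \emph{loud} if $\ch{Out}$ has a particle within $a$ of the origin at each time in $[-3b,0]$. Let
\[
\Good=\big\{F_k\cap\Bx_k(0;2K_k,2\kappa_k\Lambda_k)=\emptyset\text{ for all }k\geq0\big\}.
\]

\begin{proposition}[The bottom level]\label{prop:base}
There is a local function $\varphi$ with values in $\{0,1\}$ such that the following holds on $\Good$, for all $T>5$. If $\Net_0$ has a quiet upper solution after $-T-\kappa_0b_0$, then $\varphi(X^0_t)=0$ for all $t\in\{-5,-4,-3\}$. If it has a loud lower solution after that time, then $\varphi(X^1_t)=1$ for one of these $t$.
\end{proposition}

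\begin{proposition}[One level down]\label{prop:down}
On $\Good$, if $\Net_{k+1}$ has a quiet upper solution after $\theta$, then $\Net_k$ has one after $\theta+\kappa_{k+1}b_{k+1}$. The same holds for loud lower solutions.
\end{proposition}

\begin{proposition}[Faults are rare]\label{prop:rare}
$\mathbb P(\Good)\geq0.99$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:stable}]
Fix $T>5$ and work on $\Good$. Choose $k$ with $b_k\geq T$, and put $\theta=-T-\sum_{j\leq k}\kappa_jb_j$. Then $\theta\geq-3\kappa b$.

Compute an upper solution of $\Net_k$ from an empty past at time $\theta$. A wire outputs a particle only if its premise has one nearby, and the delay line takes a time at least $5\kappa b$. A particle of $\ch{Out}$ in $\Bx_k(0;10,\kappa)$ would therefore trace back, without meeting $F_k$, to a particle before $\theta$. So this solution is quiet. Likewise, the lower solution computed from a past containing all particles is loud.

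Propositions \ref{prop:down} and \ref{prop:base} now apply. By Proposition \ref{prop:rare}, the average of $\mathbb E\varphi(X^0_t)$ over $t\in\{-5,-4,-3\}$ is at most $0.01$, and that of $\mathbb E\varphi(X^1_t)$ is at least $0.33$. This holds for all $T>5$. Hence the Ces\`aro averages of the laws started from all-zero and from all-one have different limit points. These limit points are invariant, since the process is Feller \cite[Proposition I.1.8]{Liggett}. The jumps of $\Gen'$ can be realized at the defects, so both theorems follow.
\end{proof}

\section{Two general simulations}\label{sec:general}
Call two integers $s,\bar s\geq0$ \emph{adjacent} if $|s-\bar s|\leq1$ or $s\bar s=0$. A network is a \emph{fan} if its channels and rules are divided into \emph{blocks} $0,\dots,4n$ of size $n^{o(1)}$, the inputs are in block $0$, and each rule involves only channels of blocks adjacent to its own. All our networks will be fans. Their \emph{tables}, meaning all their data except the word functions, will depend only on the parameters. Any block of a table can be listed in time $n^{o(1)}$.

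\subsection{From networks to circuits}
A string $\pi$ is a \emph{valid program} if, for every $k$, a fixed universal Turing machine running $\pi$ evaluates the word functions of $\Net_k$ in at most $J_k$ steps, when given $\pi$, $\ell$, $k$, the rule and the arguments. We will exhibit one in Section \ref{sec:layout}.

\begin{lemma}[Circuits simulate networks]\label{lm:circuit}
From any fixed string $\pi$ and the table of $\Net_k$ one can build a circuit $\Gamma_k$ with the following properties.
\begin{enumerate}
\item It has at most $n^{0.005}$ layers. Its gates form blocks $0,\dots,4n$ of size at most $n^{0.005}$, and the feeders of a gate lie in adjacent blocks. The feeder relation is decidable in time $n^{o(1)}$.
\item If $\pi$ is valid and $H$ is an upper solution of $\Net_k$ after $\theta$, then $\Gamma_k$ has an upper solution after $\theta$ whose output registers are $\reg_z^+(H_i)$.
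\item Suppose also that $\Bx_k(z;1,1/4)$ meets $S^-$ for every $z\notin F$. If $H$ is a lower solution after $\theta$, then $\Gamma_k$ has a lower solution after $\theta+3b$ whose output registers are $\reg_z^-(H_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Construction.} Let $x$ be the site of the host. For each premise $(j,d)$ of each rule, the first layer forms a \emph{received array}. This is the OR of the output registers of channel $j$ over the hosts at sites $y$ with $|y+d-x|\leq3a$. Each register is permuted so as to describe the shifted particles seen from $x$.

The \emph{bucket} $(p,u)$ of an array consists of its bits $(p,u,\cdot,\cdot)$. It is \emph{complete} if it has a $1$ for every $\bar p$. It \emph{describes} a particle within $4a$ of $x$ if it is complete and equals the same bucket of the register of that particle. The particle is then determined by the Chinese remainder theorem.

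For a map, consider the following machine. It reads one residue for each $\bar p$ from each of two buckets and recovers the two particles. It applies the rule by running $\pi$ for $J$ steps. It prints the register of the result if the result exists and lies within $a$ of $x$, and prints zeros otherwise. Its running time is at most a universal power of $J$, and so is the size of the circuit given by its computation tableau. We put this circuit in dual-rail form: each bit is carried with its negation, so that only AND and OR are used. Both rails of each binary digit of a residue are ORs of bits of the bucket. The indicator that both buckets are complete is monotone. We use it in place of the constant $1$, and we AND each output with it.

We obtain a monotone \emph{unit} that is correct on buckets describing particles, and returns zero if a bucket is incomplete. The rule is represented by
\[
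\bigwedge_{p\leq J^3}\ \bigvee_{u_1,u_2}\ \mathrm{unit}\big(\text{bucket }(p,u_1)\text{ of premise 1},\ \text{bucket }(p,u_2)\text{ of premise 2}\big).
\]
For a meet, we take the bitwise AND of the received arrays and proceed in the same way, with one bucket and the identity rule. The output register of a channel is the OR over the rules with this target. For an input channel, it is a copy of the input gates.

Gates are put in the block of their rule or channel. The depth and the size of a block are at most $n^{o(1)}J^{C_0}$, with $C_0$ universal. We fix $h\leq10^{-5}$ with $100hC_0\leq0.004$. The wiring of a tableau is a local function of the indices, and deciding it does not require running $\pi$. This proves 1.

\textbf{Upper solutions.} Give the output and input gates the values $\reg_z^+(H_i)$. Evaluate the other gates, or set them to $1$ if $z\in F$. Since there are more than $J$ words, $\reg^+_z(H_i)$ is all-one whenever $H_i$ contains all particles at $z$. This settles $z\in F$.

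For other $z=(x,t)$ we bound the result of each rule. Call a premise \emph{small} if the part $A$ of $A^+(t)$ within $4a$ of $x$ has at most $J$ particles. Its received array is then at most $\reg_x(A)$. A premise that is not small is crowded at every site within $a$ of $x$. The small premises have at most $MJ$ particles in total, and a difference of two codes has $O(\log n)$ prime factors. So some prime $p\leq J^3$ separates all their codes. For this $p$, each complete bucket of a small premise describes one of its particles.

For a map with two small premises, the term $p$ is thus dominated by the register of the upper output. If a premise has no particle within $4a$, the result is zero. In the remaining case, the upper output contains all particles at $z$. For a meet with no small premise, the upper output again contains all particles at $z$. Otherwise, a complete bucket $(p,u)$ of the AND describes a particle common to all small premises. If it is within $a$ of $x$, it belongs to the upper output. This proves 2.

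\textbf{Lower solutions.} Use the values $\reg_z^-(H_i)$ and evaluate the other gates. A particle counted in $\reg_z^-(H_i)$, where $i$ is not an input, is produced by a rule from particles outside $F$. Each of these is counted by a host of $S^-$ that is earlier than $z$ by a time in $[b/2,5b/2]$ and is read by $z$. So each received array dominates the register of the corresponding particle. By monotonicity, every term $p$ dominates the register of the produced particle.
\end{proof}

\subsection{Correction of faults}
We now build $\Net_k$ from $\Net_k^*$. Information is kept in $M$ distant copies, which travel at very different times.

\paragraph{Replicas and cables.} Each channel $i$ has \emph{replicas} $(i,l)$, $0\leq l<M$, meant to hold $H_i+l\tau a$. The replicas of an input are inputs, with the shifted histories. Fix a rule with target $i$, an index $l$ and a premise $(j,d)$. For each $0\leq e<M$ we add a \emph{cable}, which is a chain of $\Lambda-2$ wires starting at $(j,e)$, with total displacement $d+(l-e)\tau a$. This displacement is carried by $512M$ consecutive wires, which are followed by exactly
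\[
w_e=512M(4\kappa^2)^{e+1}
\]
wires. A \emph{vote} channel receives the meet of every set of $2r+1$ cable ends. Finally, the original rule is applied to the vote channels of its premises, with target $(i,l)$. All other displacements are $0$.

The new channels and rules go in the block of the channel or rule they come from. The delay line starts at $(\ch{Pay},0)$ and lies in block $0$. By \eqref{eq:sizes}, $\Net_k$ is a fan if $\Net_k^*$ is.

\paragraph{Uncorrected faults.} A \emph{burst} is a set $\Bx_k(z;100K,100\kappa)$. Define
\[
F_k^*=\big\{z:\ F_k\cap\Bx_k(z;2M\tau,2\kappa\Lambda)\text{ cannot be covered by $r$ bursts}\big\},\qquad F_k^\sharp=\Bx_k(F_k;K,\kappa\Lambda).
\]

\begin{lemma}[Isolated bursts are corrected]\label{lm:correct}
Let $H$ be an upper (resp.\ lower) solution of $\Net_k^*$ after $\theta$. Give $(i,l)$ the history $H_i+l\tau a$, with all particles at the points of $F^\sharp_k$ added (resp.\ removed), and compute the other channels. This is an upper (resp.\ lower) solution of $\Net_k$ after $\theta$.
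\end{lemma}

\begin{proof}
Only the final rules need checking. Fix $z=(x,t)$ and $l$. We may assume that $z\notin F_k^*$ and $(x+l\tau a,t)\notin F_k^\sharp$, since otherwise the replica is full (resp.\ empty) at that point.

Fix a premise $(j,d)$. After $s$ wires, cable $e$ has moved the site $x-d+e\tau a$ to some site $x_s$. Its \emph{tube} at stage $s$ consists of the points within $5(\Lambda-s)a$ of $x_s$, with time in $t-(\Lambda-s)[b/\kappa,\kappa b]$. Call the cable \emph{bad} if some point of $F_k\cap\Bx_k(z;2M\tau,2\kappa\Lambda)$
\begin{itemize}
\item is within $2Ka$ of the site $x-d+e\tau a$, or
\item has its time in $t-[w_e/\kappa,\,2\kappa w_e]\,b$.
\end{itemize}
As $e$ varies, these sites are $512Ka$ apart, and these intervals are more than $200\kappa b$ apart. So a burst makes at most two cables bad, and at most $2r$ cables are bad.

The tube of a good cable avoids $F_k$. Indeed $R\leq K$, so the first condition covers the stages before the travel, the second covers the travel, and our assumption on $F_k^\sharp$ covers the later stages. By the first condition, stage $0$ also avoids $F_k^\sharp$.

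Suppose that $H$ is an upper solution and that the premise is not crowded at $z$ in $\Net_k^*$. By induction on $s$, the content of a good cable inside its tube is contained in the corresponding translate of $A^+(t)$, and no crowding occurs. Every meet of the vote involves a good cable. Hence, within $5a$ of $x+l\tau a$, the upper value of the vote at time $t$ is contained in $A^+(t)+l\tau a$. This applies to every premise that is not crowded, and in particular to one with no particle within $Ra$. For both kinds of rules, the upper output of the final rule at $(x+l\tau a,t)$ is therefore contained in the shifted upper output of the original rule at $z$.

Suppose that $H$ is a lower solution. A particle used by the rule has some delay $s\in[\Lambda b,2\Lambda b]$. With delay $s/\Lambda$ at each stage, it passes through all good cables. There are at least $2r+1$ of them, so it passes the vote.
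\end{proof}

\section{Rare events and the spin system}\label{sec:base}
\subsection{Sources}\label{sec:sources}
Each level needs sparse random sets of prescribed densities. We obtain them from long runs of ones by repeated squaring. Uncertain timing distorts the density at each squaring, so we square each set long before it is used.

Let $q=3/h$ and $\mu_m=\ell2^{m/q}$. The source of index $m$ will have density about $2^{-\mu_m}$, and $\mu_{m+q}=2\mu_m$. Let $m_k(D)$ be the largest $m$ with $2^{(1+h)\mu_m}\leq Dn_k^{-3h}$. The \emph{courier}, \emph{host} and \emph{top} indices are
\[
\ci_k=m_k(n^{0.85}\Lambda ab),\qquad \hi_k=m_k(a'b'),\qquad \ti_k=m_*+kq/3,
\]
and $\hi_{-1}=m_0(a_0)$. For $m_*$ large, $\hi_{k-1}\leq\ci_k\leq\hi_k\leq\ti_k-q$. A \emph{territory} is a set $\Ter_k(z,1)$, where
\[
\Ter_k(D,u)=\Bx_k(D;un^{0.65},un^{0.1}).
\]

The network $\Net_k^*$ has one input for each $m\in[\ci_k,\ti_k]$. It is described by a \emph{source}, which is a triple $(\Sigma^-,\Sigma^+,E)$ of subsets of $\Z^2$ with $\Sigma^-\subset\Sigma^+$. The lower input history has the particle $(x,0)$ at time $t$ for each $(x,t)\in\Sigma^-$. The upper one has $(x,0)$ at all times within $n^{0.1}b$ of $t$ for each $(x,t)\in\Sigma^+$. It also has all particles at the points of $\Ter_k(E,1)$.

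\paragraph{Squaring.} For each $m\in[\ci_{k+1},\ti_{k+1}]$, the network $\Net_k^*$ has a channel $\ch{Src}_m$ in block $0$, described by a \emph{raw triple} $(\tilde\Sigma^-,\tilde\Sigma^+,\tilde E)$. If $m\leq\ti_k$, these are the input $m$ and its source.

If $m>\ti_k$, let $(\Sigma^-,\Sigma^+,E)$ be the source $m-q$, and let $d=32n^{0.65}a$ be a spatial shift. Two chains of $d/(\tau a)$ wires leave the input $m-q$, with total displacements $0$ and $d$. The channel $\ch{Src}_m$ is their meet. With $N=\Ter_k(\Sigma^+\cup E,5)$, put
\begin{equation}\label{eq:square}
\begin{gathered}
\tilde\Sigma^-=\Sigma^-\cap(\Sigma^-+d),\qquad
\tilde\Sigma^+=\big(\Sigma^+\cap(N+d)\big)\cup\big((\Sigma^++d)\cap N\big),\\
\tilde E=\Z^2\cap\Ter_k(E,3)\cap\big(\Ter_k(E,3)+d\big),
\end{gathered}
\end{equation}
and delay these sets by $(d/(\tau a)+1)\Lambda b$.

The set $\Sigma^+$ will have $O(n^h)$ points per territory. The chains have at most $n^{0.05}$ wires, so along them delays and crowding spread by less than one territory. Since a meet is contained in any uncrowded premise, the computed histories of $\ch{Src}_m$ have the following properties in both cases.
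\begin{itemize}
\item The lower one contains $(x,0)$ at time $t$ for every $(x,t)\in\tilde\Sigma^-$ outside $\Ter_k(F_k^*,O(1))$.
\item Outside $\Ter_k(\tilde E\cup F_k^*,O(1))$, the upper one contains only particles $(x,0)$ at times within $O(n^{0.1}b)$ of a point of $\tilde\Sigma^+$ at site $x$.
\end{itemize}

\paragraph{Trimming.} Let $Y$ be the set of $z\in\Z^2$ such that $\Ter_{k+1}(z,1)$ contains more than $n_{k+1}^h$ points of $\tilde\Sigma^+$. The source $m$ of level $k+1$ is
\begin{equation}\label{eq:trim}
\Big(\tilde\Sigma^-\setminus\big(Y\cup\Ter_{k+1}(F^*_k,1)\big),\quad \tilde\Sigma^+\setminus Y,\quad \tilde E\cup Y\cup\{(x,\lfloor t\rfloor):(x,t)\in F_k^*\}\Big),
\end{equation}
delayed by $b_{k+1}$. Its second set has $O(n_{k+1}^h)$ points per territory, as promised.

\paragraph{Runs.} The sources of level $0$ are given by \eqref{eq:trim} with $k=-1$, using the following raw triples and the set $F^*_{-1}$ defined below. Let $\delta=\ell^{-2}$, and consider the sites $x+1,\dots,x+\lceil\mu_m\rceil$. There is an \emph{$m$-run} at $x$ if all their spins are $1$. For $m\leq\ti_0$, let $\tilde E=\emptyset$ and declare:
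\begin{itemize}
\item $(x,t)\in\tilde\Sigma^-$ if none of these sites rings in $[t,t+\delta]$, and at time $t$ the last ring of each has age at most $\kappa_0$ and label at most $1/2$;
\item $(x,t)\in\tilde\Sigma^+$ if, at some time in $[t,t+1]$, none of these sites has a last ring of age at most $\kappa_0$ with label above $1/2+\gamma$.
\end{itemize}
Away from defects, a point of $\tilde\Sigma^-$ gives a run in $X^1$ throughout $[t,t+\delta]$, and a run in $X^0$ at $(x,t)$ implies $(x,\lfloor t\rfloor)\in\tilde\Sigma^+$. We write $Z^\pm$ for the sets $\tilde\Sigma^\pm$ of index $\hi_{-1}$.

\subsection{The function $f$ and the proof of Proposition \ref{prop:base}}
Here $k=0$. A \emph{signal} is an output gate of $\Gamma_0$ or an index in $[\ci_0,\ti_0]$. There are at most $n^{1.01}$ signals. By Erd\H os and Tur\'an \cite{ET}, for every $N$ there are $N$ integers in $[1,O(N^2)]$ whose non-zero differences are all distinct. We can therefore choose disjoint sets $C_\sigma\subset[1,a]$ of size $n^{1.1}$, one for each signal, such that $x+C_\sigma$ and $y+C_{\bar\sigma}$ share at most one site when $(x,\sigma)\neq(y,\bar\sigma)$.

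Let $\vartheta=40/\kappa$. For a configuration $\eta$ we make the following definitions.
\begin{itemize}
\item A signal $\sigma$ is \emph{read} at $x$ if the average of $\eta$ on $x+C_\sigma$ is at least $1/2+\gamma\vartheta$.
\item An index $m$ is \emph{written} at $x$ if there is an $m$-run at $x$.
\item An output gate is \emph{written} at $x$ if there is an $\hi_{-1}$-run at $x$ and the gate evaluates to $1$ in a copy of $\Gamma_0$ at $x$. In this copy, an external feeder $\sigma$ at site $y$ has value $1$ if $\sigma$ is read at $y$. The input gates of the replica $(m,l)$ hold the register of those particles $(y+l\tau a,0)$ within $a$ of $x$ for which $m$ is read at $y$.
\end{itemize}
Finally,
\[
f(\eta)=1\iff 0\in x+C_\sigma\text{ for some signal $\sigma$ written at some site $x$}.
\]
This function is local and increasing. Let $\varphi$ be the indicator that some output gate of $\ch{Out}$ is written within $2a$ of the origin.

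\paragraph{Faults of level $0$.} Let $F^*_{-1}$ be the set of $z=(x,t)$ where one of the following happens.
\begin{enumerate}
\item $\Bx_0(z;2,\kappa)$ contains a defect, or more than $n^{70h}$ points of $Z^+$.
\item $\Bx_0(z;1,1/4)$ contains no point of $Z^-$.
\item For some signal $\sigma$, interval $I\subset[0,\kappa]$ and $p\in[0,1]$, the fraction of sites of $x+C_\sigma$ whose last ring has age in $I$ and label at most $p$ differs from $p\int_Ie^{-s}ds$ by more than $\gamma\vartheta/100$.
\end{enumerate}
Put
\begin{gather*}
F_0=\Bx_0(F^*_{-1};20K,2\kappa),\\
S_0^+=F_0\cup\{(x,t):(x,\lfloor t\rfloor)\in Z^+\},\qquad S_0^-=Z^-\setminus\Bx_0(F_{-1}^*;3K,1).
\end{gather*}
Then the condition in part 3 of Lemma \ref{lm:circuit} holds.

\begin{lemma}[Reading what was written]\label{lm:read}
Let $(x,t)\notin F^*_{-1}$.
\begin{enumerate}
\item If $\sigma$ is read at $x$ in $X_t^0$, then it was written at $x$ at some time in $[t-\kappa,t-4/\kappa]$.
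\item Let $t\in[s+\delta,s+13]$. If $\sigma$ is written at $x$ in $X^1$ at all times of $[s,s+\delta]$ later than $-T$, then it is read at $x$ in $X^1_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\sigma$ was not written at $x$ in the interval of part 1. All writing requires an $\hi_{-1}$-run. So during $[t-\kappa,t]$, other written signals cover at most $n^{1.01+70h}$ sites of $x+C_\sigma$. Any other site whose last ring has age in $[4/\kappa,\kappa]$ has spin $1$ only if the label is at most $1/2$. If the age is smaller, the label must be at most $1/2+\gamma$. The average spin is thus at most
\[
\tfrac12+4\gamma/\kappa+e^{-\kappa}+3\gamma\vartheta/100+n^{-0.05}<\tfrac12+\gamma\vartheta .
\]
In part 2, a site has spin $1$ if its last ring has age at most $\kappa$ and label at most $1/2$. It also has spin $1$ if this ring is in $[s,s+\delta]$ and has label at most $1/2+\gamma$. The average is at least $\frac12-e^{-\kappa}+\gamma\delta e^{-13}-3\gamma\vartheta/100$. This exceeds $\frac12+\gamma\vartheta$, because $\vartheta=4\cdot10^{-11}\delta$. Both bounds remain true for sites whose last ring precedes $-T$.
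\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:base}]
Let $v$ be the upper solution of $\Gamma_0$ given by Lemma \ref{lm:circuit}. We claim that if a gate $\sigma$ is written at $z$ in $X^0$, then $z\in S_0^+$ and $v(z,\sigma)=1$. Nothing is written before $-T$, and we use induction over time intervals of length $4/\kappa$. The claim is clear for $z\in F_0$.

For other $z$, the run gives $z\in S_0^+$. By Lemma \ref{lm:read} and the induction hypothesis, each external feeder that is read has value $1$ at a host earlier by a time in $[b/\kappa,\kappa b]$. An index $m$ is read only at points of $F^*_{-1}$, or within time $\kappa+1$ of a point of $\tilde\Sigma^+$ at the same site. By \eqref{eq:trim}, the particle is then in the upper input history. The claim follows by monotonicity, layer by layer.

For a lower solution $v$, we claim that $v((x,t),\sigma)=1$ implies that the output gate $\sigma$ is written at $x$ in $X^1$ at all times of $[t,t+\delta]$ later than $-T$. The run is present. The feeders are earlier by a time in $[2,12]$, so they are read, by induction and Lemma \ref{lm:read}. The lower input particles come from runs earlier by a time in $[3,5]$ and far from $F^*_{-1}$, so they are read too. This proves the claim.

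For a quiet solution, the register of $\ch{Out}$ vanishes at all hosts relevant to $\varphi$. For a loud one, the particle of $\ch{Out}$ at time $-4$ is counted by a host of $S_0^-$ within $2a$ of the origin, at a time in $\{-5,-4,-3\}$.
\end{proof}

\section{Running a circuit without a clock}\label{sec:layout}
We now complete the definition of $\Net_k^*$. A host of $\Gamma_{k+1}$ will be a motionless row of particles, which stores the states of its ports until it dies of age. It has too many gates to transmit all their values at once. Instead, a column transmits only when a courier happens to appear next to it.

In this section, time is counted in \emph{steps} of length $\Lambda b$, so that $b'$ is $n$ steps. We write $\langle D;u,v\rangle=\Bx_k(D;u,\Lambda v)$. Let $L=K'Q$ and $V=L/\tau$. Then
\begin{equation}\label{eq:LV}
La=K'a',\qquad L\geq n^{1.01},\qquad n^{0.41}\leq V\leq n^{0.414}.
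\end{equation}
Two inequalities drive the proof. Since $nR\ll L$, crowding spreads by less than the range of the next level during the life of a host. Since $V^2\ll n^{0.85}$, transmissions seldom overlap.

\subsection{The network}
Words encode pairs of integers of size at most $n^2$, with $0$ encoding $(0,0)$. Write $[x;\chi,u]$ for the particle at site $x+ua$ with word $(\chi,u)$. We call $x$ its \emph{anchor} and $\chi\in[-3Q,3Q]$ its \emph{column}. The particles $[x;\chi,\chi]$ are \emph{column particles}. A \emph{move} changes $u$ by $0$, $\pm1$ or $\pm\tau$. Consider the sets of integers
\begin{align*}
\Off&=\{j\tau:|j|\leq V\}\cup\big(\{0,\pm L\}+[-10Q,10Q]\big),\\
\Off'&=\{j\tau:0\leq j\leq512M'V\}\cup\big(\{512lL:0\leq l<M'\}+[-10Q,10Q]\big).
\end{align*}
All operations below are meets or maps, with displacement $0$ unless a particle moves.

\paragraph{Control channels.}
\begin{enumerate}
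\item $\ch{Age}_0$ is the input $\hi_k$. For $s<4n$, a particle $[x;\chi,\chi]$ of $\ch{Age}_s$ produces in $\ch{Age}_{s+1}$ the column particles with anchor $x$ and column within $1$ of $\chi$. Wires collect these channels into $\ch{Alive}$ for $s\geq1$, into $\ch{Young}$ for $1\leq s\leq n^{0.9}$, and into $\ch{Old}$ for $s\geq n/8$.
\item $\ch{Bus}_0$ receives the column particles of $\ch{Alive}$ that are within $a$ of a particle of the input $\ci_k$. For $s<4V$, the channel $\ch{Bus}_{s+1}$ is obtained from $\ch{Bus}_s$ by all moves that keep $u-\chi\in\Off$. Wires collect these channels into $\ch{Bus}$.
\item For each $m\in[\ci_{k+1},\ti_{k+1}]$, a chain of $2n$ channels leaves $\ch{Src}_m$. In its first $n^{0.42}$ stages, particles $[x;0,u]$ make all moves that keep $u\in\Off'$. Later they stay still. Wires collect the chain into $\ch{Flood}_m$.
\end{enumerate}

\paragraph{Tracks.} Each gate of $\Gamma_{k+1}$ receives its own pair $(i,\chi)$, formed of a \emph{track} $0\leq i\leq n$ and a column. The input gates of all replicas of the input $m$ are placed on a \emph{private track} for $m$. The rest of block $0$ is placed on track $0$. The other blocks are placed in order on tracks $1,2,\dots$, with $n^{0.2}$ blocks per track. This fits, since $n^{0.2}(n')^{0.005}\leq Q$ and $4n'/n^{0.2}=o(n)$.

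One further track is the \emph{payload track}. In each of its columns, we let the first port be fed internally by all output gates of $\ch{Out}$. Unused pairs and the pairs of the payload track count as gates that feed nothing. Every gate has its feeders on adjacent tracks.

\paragraph{Data channels.} Track $i$ has channels $P_{i,1},P_{i,2}$ for its ports and $G_i$ for its values. It also has raw versions $\tilde P_{i,1},\tilde P_{i,2},\tilde G_i$. The only rules with the former as targets are the \emph{filters}
\[
P_{i,e}=\text{meet of $\tilde P_{i,e}$ and }\ch{Alive},\qquad G_i=\text{meet of $\tilde G_i$ and }\ch{Bus}.
\]
The channel $\tilde G_i$ receives the meet of $P_{i,1}$ and $P_{i,2}$. It also receives the results of all moves of particles of $G_i$ that keep $u-\chi\in\Off$. The channel $\tilde P_{i,e}$ receives a wire from $P_{i,e}$, which keeps a port on. Through maps, it also receives a column particle $\xi=[x;\chi,\chi]$ in four cases, where $j$ is a track adjacent to $i$.
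\begin{enumerate}
\item[(a)] $\xi\in\ch{Alive}$ is within $a$ of some $[x;\bar\chi,u]\in G_j$, and $(j,\bar\chi)$ is an internal feeder of port $e$ of $(i,\chi)$.
\item[(b)] $\xi\in\ch{Young}$ is within $a$ of some $[y;\bar\chi,u]\in G_j$, and $(j,\bar\chi)$ at site $y$ is an external feeder of this port at site $x$.
\item[(c)] $\xi\in\ch{Old}$, and the port is an alarm.
\item[(d)] $\xi\in\ch{Young}$ is within $a$ of some $[y;0,u]\in\ch{Flood}_m$, the gate $(i,\chi)$ is an input gate of a replica $(m,l)$, and the particle $(y+l\tau'a',0)$ is within $a'$ of $x$ and sets this bit of the register. This rule exists only on the private track for $m$.
\end{enumerate}
The difference of the two anchors is determined by the arguments of the word function, so these are indeed maps.

Put stage $s$ of every chain, and track $s$, in block $s$. Put the inputs and the collecting channels in block $0$, and each rule in the largest block it involves. Then $\Net_k^*$ is a fan.

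\paragraph{A valid program.} The tables of $\Net_k^*$ and $\Net_k$ depend only on the parameters. Their word functions use the feeder relation of $\Gamma_{k+1}$, which is built from a string $\pi$ and the table of $\Net_{k+1}$. By part 1 of Lemma \ref{lm:circuit}, one algorithm, given $\pi$, $\ell$ and $k$, evaluates these word functions in time $n^{o(1)}$, without running $\pi$. We take for $\pi$ the text of this algorithm. It does not depend on $\ell$ or $k$, so it is valid when $\ell$ is large. All networks and circuits are now defined.

\subsection{Faults and hosts of the next level}
Let $(\Sigma^-_\hi,\Sigma^+_\hi,E_\hi)$ and $(\Sigma^-_\ci,\Sigma^+_\ci,E_\ci)$ be the host and courier sources of level $k$. The \emph{bad set} $\Bad$ consists of $F_k^*\cup E_\hi\cup E_\ci$ and of the points $z$ where one of the following holds.
\begin{enumerate}
\item[(B1)] $\langle z;10Q,10\kappa n\rangle$ contains more than $n^{70h}$ points of $\Sigma_\hi^+$.
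\item[(B2)] $\langle z+a\Off;2R,5\kappa V\rangle$ contains more than $n^{2h}$ points of $\Sigma^+_\ci$. Here $a\Off$ shifts space.
\item[(B3)] $\langle z;Q,n/4\rangle$ misses $\Sigma_\hi^-$, or $\langle z;1,n^{0.85}\rangle$ misses $\Sigma_\ci^-$.
\item[(B4)] $z\in\Sigma^+_\hi$ has a \emph{twin}, that is, a point of $\Sigma^+_\hi$ at the same site, between $Q$ and $20\kappa n$ steps away.
\end{enumerate}
We define
\[
F_{k+1}=\langle\Bad;20L,40\kappa n\rangle=\Bx_{k+1}(\Bad;20K',2\kappa'),\qquad S^-_{k+1}=\Sigma^-_\hi\setminus\langle\Bad;3L,5n\rangle .
\]
For $S^+_{k+1}$ we take a maximal subset of $\Sigma^+_\hi$ in which points at the same site are at least $Q$ steps apart. By (B3), the condition in part 3 of Lemma \ref{lm:circuit} holds at level $k+1$.

\begin{lemma}[Upper simulation]\label{lm:upper}
An upper solution $v$ of $\Gamma_{k+1}$ after $\theta$ yields an upper solution of $\Net_k^*$ after $\theta+7\kappa b'$ with the following property. If $\ch{Pay}$, defined as the first port channel of the payload track, has a particle at $z\notin F_{k+1}$, then some host in $\Bx_{k+1}(z;3,7\kappa)$ lies in $F_{k+1}$ or has a non-zero register for $\ch{Out}$.
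\end{lemma}

\begin{lemma}[Lower simulation]\label{lm:lower}
A lower solution $v$ of $\Gamma_{k+1}$ after $\theta$ yields a lower solution of $\Net_k^*$ after $\theta+b'$ with the following property. If a host $(x,t_0)\in S^-_{k+1}$ has a non-zero register for $\ch{Out}$, then $\ch{Pay}$ contains all column particles with anchor $x$ throughout $t_0+[b'/2,4b']$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:down}]
Apply Lemma \ref{lm:circuit}, then Lemma \ref{lm:upper} or \ref{lm:lower}, then Lemma \ref{lm:correct}. The loss of time is at most $\kappa'b'$.

Suppose that the solution of $\Net_{k+1}$ is quiet. On $\Good$, Lemma \ref{lm:upper} shows that $\ch{Pay}$ is empty in $\Bx_{k+1}(0;1,1)$. The part of the delay line that influences $\Bx_k(0;10,\kappa)$ lies in this box and avoids $F_k^\sharp$. So the new solution is quiet.

Suppose that the solution is loud, and let $t\in[-b',0]$. The particle of $\ch{Out}$ at time $t-2b'$ is counted by a host within $2a'$ of the origin and within $b'/4$ of that time. The columns of this host have spacing $a$ and extend $3a'$ to each side. By Lemma \ref{lm:lower}, $\ch{Pay}$ has a particle within $a$ of the origin at time $t$. These particles pass through the delay line, so the new solution is loud.
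\end{proof}

It remains to prove the two lemmas.

\begin{proof}[Proof of Lemma \ref{lm:upper}]
\textbf{Control.} Compute the inputs, the squaring chains and the control channels. Call a particle \emph{ideal} if it is derived from $\Sigma^+_\hi$ and $\Sigma_\ci^+$ without using faults, the sets $E$, or crowding. Give a host $z=(x,t_0)\in S^+_{k+1}$ the \emph{life} $I(z)=t_0+[-2Q,6\kappa n]$.

Each rule takes between $1/\kappa$ and $\kappa$ steps. So each ideal particle of the age and bus channels, or of their upper values, \emph{belongs} to a host $z$: it has anchor $x$, its time is in $I(z)$, and it lies within $2La$ of $x$. For $\ch{Young}$, its time is at most $t_0+2\kappa n^{0.9}$. For $\ch{Old}$, its time is at least $t_0+n/(9\kappa)$.

Consider a point outside $\langle\Bad;3L,\kappa n\rangle$. We count ideal particles within $Ra$ and $O(\kappa)$ steps of it. By (B1), there are at most $n^{70h+o(1)}$ column particles. A bus particle is determined by a courier, an offset in $\Off$, and a column particle next to that courier. By (B1) and (B2), there are at most $n^{72h+o(1)}<J$ such triples. The same count covers the results of one further move.

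Ideal particles therefore cause no crowding there. All other particles originate in $\langle\Bad;3L,\kappa n\rangle$. They spread by at most $(R+1)a$ in each of the $4n$ age stages, and by at most $(\tau+R)a$ in each of the $4V$ bus stages. By \eqref{eq:LV}, they stay in $\langle\Bad;8L,6\kappa n\rangle$.

The same argument applies to $\ch{Flood}_m$, whose particles spread by at most $n^{1.03}a$ and $3\kappa n$ steps. This is $o(1)$ territories of level $k+1$. Particles derived from $\tilde\Sigma^+$ can cause crowding only next to the set $Y$ of \eqref{eq:trim}. Let $E_m$ be the third set of the source $m$ of level $k+1$. Then, outside $\Ter_{k+1}(E_m,1/4)$, the channel $\ch{Flood}_m$ is not crowded and contains only particles derived from $\tilde\Sigma^+\setminus Y$.

\textbf{Data.} Call a host \emph{broken} if it lies in $\langle\Bad;13L,15\kappa n\rangle$. Give the value $1$ to the added gates that feed nothing. Call a port of a host $z$ \emph{allowed} in each of these cases:
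\begin{itemize}
\item it is on in $v$, or it belongs to an input gate of value $1$;
\item $z\in F_{k+1}$;
\item it is on the private track for $m$, and $z\in\Ter_{k+1}(E_m,1/2)$.
\end{itemize}
In the last case, the registers of all replicas of the upper input $m$ are all-one. So, for hosts later than $\theta$, a gate with two allowed ports has value $1$.

Let $P_{i,e}$ consist of the ideal particles of the upper value of $\ch{Alive}$ that belong to a host for which port $e$ of $(i,\chi)$ is allowed. Let $G_i$ consist of the ideal particles of the upper value of $\ch{Bus}$ that belong to a host for which $(i,\chi)$ has value $1$. If the host is not broken, we keep alarm ports and output gates only at times at least $t_0+n/(9\kappa)$. Add to these channels all particles at the points of $\langle\Bad;9L,7\kappa n\rangle$, and compute the raw channels. The stated property of $\ch{Pay}$ holds, and only the filters remain to be checked.

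\textbf{The filters.} Let $\xi$ be a particle in the upper output of a filter, at a time $t>\theta+7\kappa b'$ and outside $\langle\Bad;9L,7\kappa n\rangle$. The control premise is not crowded there, so $\xi$ is ideal. It belongs to a host $z=(x,t_0)$ later than $\theta$. If $z$ is broken, then $\xi$ is in the target channel. The same is true in the third case of an allowed port.

Otherwise, the raw channel near $\xi$ contains only particles covered by the count above, so it is not crowded. Thus $\xi$ was produced by one of the listed rules, from particles present in the last $2\kappa$ steps. Since $z$ has no twin, those with anchor $x$ belong to $z$.

The wire and the moves preserve both the defining conditions and the restriction on times. The meet of $P_{i,1}$ and $P_{i,2}$ gives a gate with two allowed ports, hence of value $1$. For an output gate, the restriction on times is inherited from the alarm. In case (a), the port is on. In case (c), the time is late enough. In case (d), the particle $(y,0)$ is in the upper input history at time $t_0$, so the input gate has value $1$.

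In case (b), we may assume $z\notin F_{k+1}$. The sending host $(y,t_1)$ lies in $\langle z;4L,7\kappa n\rangle$, so it is not broken. Its output gate therefore has value $1$, and
\[
n/(9\kappa)\leq t-t_1\leq6\kappa n+2\kappa,\qquad |t-t_0|\leq3\kappa n^{0.9}.
\]
Since $\kappa'=20\kappa=n^{o(1)}$, the difference $t_0-t_1$ lies between $n/\kappa'$ and $\kappa'n$ steps. So the port is on in $v$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:lower}]
Compute the inputs, the squaring chains and the control channels for all times. Let the data channels contain all particles up to time $\theta+b'$, and compute them forward. This is a lower solution.

Fix $z=(x,t_0)\in S^-_{k+1}$, and count steps from $t_0$. The box $\langle z;3L,5n\rangle$ avoids $\Bad$. All column particles of $z$ are in $\ch{Alive}$ during $[4Q,4n]$, in $\ch{Young}$ during $[4Q,n^{0.9}]$, and in $\ch{Old}$ during $[n/4,4n]$. We use two observations.

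First, a column particle that enters $P_{i,e}$ at a time $t\geq4Q$ stays there throughout $[t+2,4n]$, thanks to the wire and the filter. We then say that the port is \emph{set}.

Second, suppose that both ports of $(i,\chi)$ are set at a time $t\leq7n/2$. By (B3), a courier appears within $a$ of the column at some time $t_1\in[t,t+2n^{0.85}]$. By induction on $s<2V$, at time $t_1+3+2s$ the channel $G_i$ contains every $[x;\chi,u]$ reachable in $s$ moves. Every offset in $\Off$ is reachable in $V+10Q$ moves. So all these particles appear before time $t+3n^{0.85}$. They come within $a$ of each column of $z$. They also come within $a$ of each column of any host fed by $z$, since the distance between two such columns is within $10Qa$ of $0$ or of $La$.

We claim that each output gate of value $1$ has both ports set during $[n/3,4n]$. If $t_0$ precedes $\theta+b'$ by more than $5Q$ steps, then all ports of $z$ are set from the start. For later hosts we use induction over time intervals of $n/2$ steps.

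An external feeder belongs to a host earlier by $n/2$ to $3n$ steps. By the induction hypothesis and the second observation, rule (b) sets the port that it feeds before time $5n^{0.85}$, while $z$ is young.

An input gate of value $1$ comes from a point of $\tilde\Sigma^-$ that is earlier than $z$ by $3n/4$ to $5n/4$ steps, and that lies outside $\Ter_{k+1}(F_k^*,1)$. The flood from this point covers $\Off'$ from $n^{0.42}+1$ to $2n$ steps after it. Since $l\tau'a'=512lLa$, rule (d) sets both ports before time $5n^{0.85}$.

By rule (a), each further layer takes at most $4n^{0.85}$ steps, and there are at most $n^{0.01}$ layers. Rule (c) sets the alarms by time $n/4+4$. This proves the claim. One more use of the second observation sets the first ports of the payload track before time $n/2$.
\end{proof}

\section{Faults are rare}\label{sec:proba}
The sources and the fault sets are equivariant under integer translations of the marks. The \emph{density} of such a subset of $\Z^2$ is the probability that it contains a given point. A probability is \emph{negligible} at level $k$ if it is at most $\exp(-n^{\beta})$ for a fixed $\beta>0$. Since $\mu_{\ti_{k+1}}=O((\log n)^{4/3})$, a negligible probability is much smaller than $2^{-10\mu_{\ti_{k+1}}}$.

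Let $h_0=h/2$ and $h_{k+1}=h_k+30\log_2 n_k/\mu_{\ti_k}$. The increments are at most $30\cdot2^{-m_*/q}2^{-k/12}$. We take $m_*$ so large that $h_k\leq h$ for all $k$.

\begin{lemma}[Estimates at all levels]\label{lm:estimates}
For every $k\geq0$ and every point $z$, the following hold.
\begin{enumerate}
\item[(i)] Membership of $z$ in the sets of a source of level $k$ depends only on the marks in $\Ter_k(z,2)$. For the index $m$, the densities of $\Sigma^-$, $\Sigma^+$ and $E$ are respectively
\[
\geq2^{-(1+h_k)\mu_m},\qquad\leq2^{-(1-h_k)\mu_m},\qquad\leq2^{-(3-h_k)\mu_m}.
\]
\item[(ii)] Membership of $z$ in $F_k$ depends only on the marks in $\Bx_k(z;30K,4\kappa)$. The set $F_k$ meets $\Bx_k(z;K,\kappa)$ with probability at most $n^{-1/2}$.
\item[(iii)] The set $F_k^*$ meets $\Ter_{k+1}(z,1)$ with probability at most $2^{-10\mu_{\ti_{k+1}}}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:rare}]
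By (ii) and \eqref{eq:sizes}, $\Good$ fails with probability at most $\sum_kn_k^{-1/2+o(1)}=o(1)$.
\end{proof}

To prove Lemma \ref{lm:estimates}, we need a counting estimate.

\begin{lemma}[Counting points]\label{lm:count}
Let $\Sigma\subset\Z^2$ have density $\rho$ and $O(n^h)$ points in each territory. Suppose that membership of $z$ depends only on the marks in $\Ter_k(z,O(1))$. Let $D\subset\Z^2$ be finite. Outside an event of negligible probability,
\[
|\Sigma\cap D|=O\big(n^h\max(\rho|D|,n^{h/10})\big),
\]
and $\Sigma\cap D\neq\emptyset$ if $\rho|D|\geq n^{2h}$.
\end{lemma}

\begin{proof}
Tile $\Z^2$ by territories. The expected number of tiles met by $\Sigma\cap D$ lies between $\rho|D|/O(n^h)$ and $\rho|D|$. The tiles fall into $O(1)$ classes, within which these events are independent. Chernoff's bound in each class gives the first claim. The class with the largest expectation gives the second.
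\end{proof}

We also record the effect of our choice of indices. Suppose that $m=m_k(D)$ with $n\leq D\leq n^{14}$, and that (i) holds. Since $\mu_{m+1}\leq(1+h)\mu_m$, the three densities are respectively
\begin{equation}\label{eq:dens}
\geq n^{3h}/D,\qquad\leq n^{60h}/D,\qquad\leq D^{-2.9}.
\end{equation}
In particular, for $m\geq\ci_k$, the upper bound in (i) gives less than one expected point per territory.

\begin{proof}[Proof of Lemma \ref{lm:estimates}]
The statements on dependence follow from the definitions, because a territory of level $k$ is much smaller than $\Bx_{k+1}(z;K',1)$. We prove the estimates by induction.

\textbf{Level $0$.} For runs, $\tilde\Sigma^-$ has density at least $2^{-\mu_m}/4$. Cutting $[t,t+1]$ into intervals of length $\delta$, we see that $\tilde\Sigma^+$ has density at most
\[
\ell^2(1/2+\gamma+2\delta)^{\mu_m}\leq2^{-(1-h/4)\mu_m}.
\]
These sets have range of dependence $n^{o(1)}$. So the proof of Lemma \ref{lm:count} applies with tiles of that size, and with $n^{o(1)}$ in place of the factor $n^h$.

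By \eqref{eq:dens}, the set $Y$ and the conditions on $Z^\pm$ in the definition of $F_{-1}^*$ have negligible probability. So does condition 3 of that definition. Indeed, apply Hoeffding's inequality to the $n^{1.1}$ sites of $x+C_\sigma$, with $t$, $p$ and the endpoints of $I$ on a grid of mesh $\gamma\vartheta/10^4$. Apply it also to the number of these sites that ring between consecutive grid times. Finally, take $\varepsilon=e^{-n_0}$. Then $F^*_{-1}$ meets a given territory with negligible probability, and (i) and (ii) follow for $k=0$.

\textbf{From (ii) to (iii).} If $z\in F_k^*$, a greedy choice gives $r+1$ points of $F_k$ in $\Bx_k(z;2M\tau,2\kappa\Lambda)$, none of which lies in the burst centered at another. Tile space-time by translates of $\Bx_k(0;K,\kappa)$. By (ii), the events that $F_k$ meets the tiles of such points are independent. For $z$ in a given tile, each of these tiles can be chosen in $n^{o(1)}$ ways. At most $n^3$ tiles meet a territory of level $k+1$. So the probability in (iii) is at most $n^{3-r/3}$. Since $\mu_{\ti_{k+1}}\leq2^{1+m_*/q}\,2^{k/12}\log_2n$, this proves (iii) when $r_*$ is large.

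\textbf{Sources of level $k+1$.} In each intersection of \eqref{eq:square}, the two events are independent by the choice of $d$. A set $\Ter_k(z,5)$ has at most $n^{13}$ integer points. So the raw triple of index $m$ has densities
\[
\geq2^{-(1+h_k)\mu_m},\qquad\leq4n^{13}\,2^{-(1-h_k)\mu_m},\qquad\leq n^{26}\,2^{-(3-h_k)\mu_m},
\]
where the polynomial factors occur only for $m>\ti_k$. The set $\tilde\Sigma^+$ has less than one expected point per territory of level $k+1$, and $n^{1.1h}=o(n_{k+1}^h)$. By Lemma \ref{lm:count}, $Y$ has negligible density. Together with (iii), this shows that trimming changes each density by $O(2^{-10\mu_{\ti_{k+1}}})$. These errors and the polynomial factors are absorbed by the passage from $h_k$ to $h_{k+1}$.

\textbf{Faults of level $k+1$.} We bound the probability that $\Bad$ meets $\Bx_{k+1}(z;21K',3\kappa')$. This box has at most $n^{2.1}ab$ integer points.
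\begin{itemize}
\item The contribution of $F_k^*$ is bounded by (iii).
\item By \eqref{eq:dens} and \eqref{eq:sizes}, the contribution of $E_\hi\cup E_\ci$ is at most $2n^{2.1}ab\,(n^{0.85}ab)^{-2.9}\leq n^{-3}$.
\item The expected count is at most $n^{60h+o(1)}$ in (B1). In (B2) it is at most $V^2n^{-0.85+60h+o(1)}\leq1$, by \eqref{eq:LV}. In (B3) it is at least $n^{2h}$, even for boxes of half the size. By Lemma \ref{lm:count} and a union bound, these three contributions are negligible.
\item The two points in (B4) are far enough apart to be independent. A given site thus carries twins with probability at most $(n^{60h+o(1)}/a')^2$. There are $O(K'a')$ sites, so the contribution is at most $K'n^{121h}/a'\leq(n')^{-0.8}$.
\end{itemize}
The sum is at most $(n')^{-1/2}$, which completes the induction.
\end{proof}

\end{document}
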